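\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dem}{\noindent {\bf Proof. }}
\newcommand{\fin}{\hspace*{\fill} $\square$ \vskip0.2cm}

\begin{document}

\title[Snowflakes, lattices and Schatten classes]{Snowflakes, lattices and Schatten classes \\ ---Linearization by Fourier truncations---}
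\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that H\"older embeddings of normed spaces can be linearized. If the $\theta$-snowflake of $X$ embeds with distortion $D$ in any $N$-dimensional normed space, then $X$ embeds linearly in a Banach lattice of dimension $N^{O(1)}$, with distortion $D^{1/\theta}$ up to logarithms. The converse also holds. A dimension-free form of the argument gives a linear obstruction to coarse embeddability in $L_p$, and the sharp distortion of snowflaked Schatten classes in noncommutative $L_p$-spaces. We also prove that the snowflakes of every $n$-dimensional normed space embed with bounded distortion in dimension $\exp(O(\sqrt{n \log n}))$, and we find the optimal exponent for every Schatten class. For $k \times k$ matrices with the operator or the trace norm, the least dimension is $\exp(k^{1/3+o(1)})$.
\end{abstract}

\maketitle

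\addtolength{\parskip}{+1ex}

\section*{\bf \large Introduction}

Our starting point is a property of Lebesgue spaces. Given a normed space $X$ and $0<\theta<1$, the \emph{snowflake} $X^\theta$ is the set $X$ with the distance $\|u-v\|^\theta$. When $q<p$, the $(q/p)$-snowflake of $L_q$ embeds isometrically in $L_p$ \cite{MN04}. Naor proved in \cite{N16} that no larger exponent is possible for $2<q<p$. His tool was an inequality for Fourier truncations in the hypercube, which yields the sharp form of the metric $\mathrm{X}_p$ inequality of Naor and Schechtman \cite{NS16}. Cano-M\'armol, Conde-Alonso and Parcet \cite{CCP1,CCP2} extended it to group algebras. They aimed at lower bounds for the $L_p$-distortions of Schatten classes, and left that problem open.

Metric inequalities are needed here because H\"older maps have no derivatives, so the usual reduction to the linear theory is unavailable. This difficulty is pointed out in \cite{NS16} and in the recent work of Naor and Ren \cite{NR26}. Obstructions have therefore been found one inequality at a time, as in \cite{MN08,NS16,EG26}. Hilbert targets are the classical exception. By Aharoni, Maurey and Mityagin \cite{AMM85} and Randrianarivony \cite{R06}, a Banach space embeds uniformly or coarsely in a Hilbert space if and only if it embeds linearly in $L_0$; see \cite{AKR18} for a quantitative form. Our main goal is a reduction to the linear theory for general targets.

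Banach lattices are the model case. By Assouad's theorem \cite{A83}, there is a map $g: \R \to \R^{k_\theta}$ with $g(0)=0$ and $|g(s)-g(t)| \asymp_\theta |s-t|^\theta$. Let $E$ be a lattice of dimension $L$, that is, $\R^L$ with a $1$-unconditional norm. Its convexification $E^{(1/\theta)}$ has the norm $\| |a|^{1/\theta} \|_E^\theta$. Applying $g$ to each coordinate gives
\begin{equation} \label{Eq-Lat} \tag{$\mathrm{L}_\theta$}
\Big\| \big( |g(a_l) - g(b_l)| \big)_{l=1}^L \Big\|_{E^{(1/\theta)}} \, \asymp_\theta \, \|a-b\|_E^\theta.
\end{equation}
Thus a linear embedding of $X$ in $E$ with distortion $K$ produces an embedding of $X^\theta$ in dimension $k_\theta L$ with distortion $\lesssim_\theta K^\theta$. The construction depends entirely on having coordinates. We shall see that some such coordinates must exist whenever $X^\theta$ embeds in low dimension, whatever the target norm.

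Let us fix the setup. Given $D \ge 1$, a Borel map $f: X \to Y$ with separable range is called \emph{$(\theta,D)$-admissible} when:
\begin{itemize}
\item $\|f(u)-f(v)\| \ge 1$ whenever $\|u-v\|=1$.

\vskip3pt

\item $\|f(u)-f(v)\| \le \delta_0 + D \|u-v\|^\theta$ for all $u,v \in X$.
\end{itemize}
Here $\delta_0>0$ is an absolute constant, fixed in Section \ref{sec1}. An embedding of $X^\theta$ with distortion $D$ is admissible after normalization, and the term $\delta_0$ makes room for coarse embeddings. For $0<\alpha<1$, a space is \emph{$\alpha$-Hilbertian} if it is a complex interpolation space $[Y_0,\Hcal]_\alpha$ with $\Hcal$ a Hilbert space. If $\mathcal{M}$ is a semifinite von Neumann algebra and $1<p<\infty$, then $L_p(\mathcal{M})$ is $\alpha$-Hilbertian for some $\alpha=\alpha(p)$, see \cite{PX03}.

\begin{ltheorem} \label{thmA}
Let $X$ be a normed space of dimension $n \ge 2$ which has a $(\theta,D)$-admissible map into a normed space $Y$ of dimension $N$. Then $X$ embeds linearly in a Banach lattice of dimension at most $(nN)^C$ with distortion at most
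$$C \, D^{\frac1\theta} \, \log n \, \log (nN),$$
where $C=C(\theta)$. If $Y$ is instead an $\alpha$-Hilbertian space of arbitrary dimension, the same conclusion holds with $N=1$ and $C=C(\theta,\alpha)$.
\end{ltheorem}

Together with \eqref{Eq-Lat}, this is a metric characterization of the subspaces of low-dimensional lattices, up to logarithms in the distortion and powers in the dimension. The factor $\log N$ is necessary up to powers of $\log \log N$, see Remark \ref{Rem-Log}.

Theorem \ref{thmA} depends on $n$, and infinite-dimensional questions call for a statement which does not. We say that $X$ satisfies \eqref{Eq-U} with constant $K$ if, for all finitely valued random vectors $x,y$ in $X$,
\begin{equation} \label{Eq-U} \tag{$\mathrm{U}_Q$}
\|\xi(x)\|_{L_Q} \le \|\xi(y)\|_{L_{1/2}} \ \mbox{ for all } \xi \in X^* \quad \Rightarrow \quad \|x\|_{L_Q(X)} \le K \|y\|_{L_{1/2}(X)}.
\end{equation}
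This is a hereditary relative of the Gordon--Lewis property \cite{GL74}, and a variant of the property $(S)$ of Casazza and Nielsen \cite{CN97}. It holds in subspaces of $Q$-concave lattices, where the hypothesis gives $(\E|x|^Q)^{1/Q} \le (\E|y|^{1/2})^2$ in the lattice order. For $Q \ge 2$ it implies cotype $Q$, by taking $y$ to be a Rademacher sum.

\begin{ltheorem} \label{thmB}
If a Banach space $X$ has a $(\theta,D)$-admissible map into an $\alpha$-Hilbertian space and $Q>2\theta/\alpha$, then $X$ satisfies \eqref{Eq-U} with $K \lesssim_{\theta,\alpha,Q} D^{1/\theta}$. If $X$ embeds coarsely or uniformly in a $q$-concave Banach lattice, then $X$ satisfies \eqref{Eq-U} for every $Q>q$.
\end{ltheorem}

For these targets, Theorem \ref{thmB} strengthens the cotype obstruction of Mendel and Naor \cite{MN08}. We give two applications:
\begin{itemize}
\item[i)] \textbf{Schatten classes.} Let $S_q^k$ be the $k \times k$ matrices with the Schatten $q$-norm. The least distortion of $(S_q^k)^\theta$ in any infinite-dimensional $L_p(\mathcal{M})$ with $1<p<\infty$ has order $k^{\theta|1/2-1/q|}$, even when $p=q$. The linear obstruction for lattice targets goes back to \cite{GL74,P78}. Naor and Schechtman have announced metric forms of Pisier's property $(\alpha)$ which obstruct Lipschitz and uniform embeddings of Schatten classes in commutative $L_p$ \cite{S17}.

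\vskip3pt

\item[ii)] \textbf{Quotients of $\ell_q$.} For $1<q<2$, some quotient of $\ell_q$ embeds neither coarsely nor uniformly in any lattice of finite cotype. It has type $q$, cotype $2$ and property $(\alpha)$, so these invariants do not detect the obstruction.
\end{itemize}

Theorem \ref{thmA} also leads to the dimension in Assouad's theorem. Let $N_\theta(X,D)$ be the least dimension of a normed space in which $X^\theta$ embeds with distortion $D$. If $\dim X=n$, then $X$ is $2$-isomorphic to a subspace of $\ell_\infty^{5^n}$, and \eqref{Eq-Lat} gives bounded distortion in dimension $e^{O(n)}$. We know of no better general bound in the literature. For metric spaces of doubling dimension $n$, exponential dimension is necessary \cite{M96,N18}. For normed spaces the truth is neither polynomial nor exponential. Write $d_X$ for the Banach--Mazur distance from $X$ to $\ell_2^n$, so that $d_X \le \sqrt n$ by John's theorem.

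\begin{ltheorem} \label{thmC}
There is a constant $D_\theta$ such that, for every normed space $X$ of dimension $n \ge 2$ and every $D \ge D_\theta$,
$$\log N_\theta(X,D) \, \lesssim_\theta \, \frac{d_X}{D^{1/\theta}} \sqrt{\log n} + \log n.$$
Conversely, given $d>1$ and $n \ge d^3$, some $n$-dimensional space $X$ with $d_X \le d$ satisfies $\log N_\theta(X,D) \gtrsim_\theta d/D^{1/\theta}$ for all $D \ge 1$.
\end{ltheorem}

The worst case at bounded distortion thus lies between $\exp(cn^{1/3})$ and $\exp(C\sqrt{n\log n})$. For Schatten classes we determine the exponent.

\begin{ltheorem} \label{thmD}
Let $1 \le q \le \infty$ and $s=\min\{q,q'\}$, with $q'$ the conjugate exponent. Then, for $k \ge 2$ and $D \ge D_\theta$,
$$k^{\frac{2-s}{2+s}} \, \lesssim_{\theta,D} \, \log N_\theta(S_q^k,D) \, \lesssim_\theta \, k^{\frac{2-s}{2+s}} \log k.$$
\end{ltheorem}

As in \cite{AMM85}, our linear maps are built from the frequencies of the nonlinear one. Since $\theta<1$, a Fourier truncation shows that the increments of $f$ in a direction $x$ are carried by frequencies $\xi$ with $|\xi(x)|$ bounded below. Averaging over small translations hardly changes $f$, so it cannot damp all of those frequencies. To exploit this we compare the target with a Hilbert space. That such a comparison may cost only a logarithm is the theme of Naor's average John theorem \cite{N21}, and interpolation between regular and Hilbertian bounds is used as in Pisier's memoir \cite{P10}. The upper bounds in Theorems \ref{thmC} and \ref{thmD} go in the opposite direction and synthesize slowly varying functions from high frequencies. Two problems remain open: the exact exponent in $[\frac13,\frac12]$ for general norms, and whether a coarse embedding in $L_p$ yields a linear embedding in a quasi-Banach lattice of finite cotype.

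\section{\bf Fourier truncations of snowflakes} \label{sec1}

\subsection{Harmonic analysis of admissible maps}

In this subsection $X$ is $n$-dimensional and $f: X \to Y$ is $(\theta,D)$-admissible. Complex spaces are regarded as real ones except when we interpolate. Equip $X$ with a Lebesgue measure. On $L_2(X;Y)$ consider
$$T_yF(z)=F(z+y), \qquad \partial_y = T_y-\id, \qquad T_\nu = \int_X T_y \, d\nu(y).$$
For a finite signed measure $\nu$, the operator $T_\nu$ is the Fourier multiplier with symbol $\widehat\nu(\xi)=\int e^{i\xi(y)}d\nu(y)$. Its norm is at most the total variation $\|\nu\|$, for every $Y$.

Fix a real Schwartz function $\chi$ on $\R$ with $\int \chi(s)e^{is\tau}ds=1$ for $|\tau| \le 1$. Set $C_0=2+2\|\chi\|_1$ and $\delta_0=1/(32C_0)$. Given $0<\lambda\le1$ and $v \in X$, our truncated derivative is
$$U_v = \partial_v \Big( \id - \int_\R \lambda\chi(\lambda s) \, T_{sv} \, ds \Big).$$
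It has the form $T_\nu$ with
\begin{equation} \label{Eq-Symbol}
\|\nu\| \le C_0 \qquad \mbox{and} \qquad |\widehat\nu(\xi)| \le C_0 \, 1_{\{|\xi(v)|>\lambda\}}.
\end{equation}

\begin{lemma} \label{Lem-Window}
Let $\theta<\beta<1$. There is $F \in L_2(X;Y)$ with $\|F\| \le (2nD)^{C(\theta,\beta)}$ such that $\|\partial_xF\| \ge \frac12$ for all unit vectors $x$, and
\begin{equation} \label{Eq-Upper}
\|\partial_yF\| \le \delta_0 + D\|y\|^\theta + \|y\|^\beta \quad \mbox{for all} \quad y \in X.
\end{equation}
\end{lemma}

\dem Assume $f(0)=0$ and define $R \ge 1$ by $R^{\beta-\theta}=8Dn^\theta$. Let $F=wf$, where $w$ is the $L_2$-normalized multiple of $e^{-\|z\|/R}$. Integration in polar coordinates gives $\int \|z\|^2w^2 = n(n+1)R^2/4$. Hence $\|F\| \le 2D(nR)^\theta = R^\beta/4$. Now write
$$\partial_yF = w \, \partial_y f + \Big(1-\frac{w}{T_yw}\Big) T_yF.$$
If $\|y\| \le R$, the last term has norm at most $2\|y\| \|F\|/R \le \frac12\|y\|^\beta$. Both assertions for such $y$ follow from admissibility. If $\|y\|>R$, then $\|\partial_yF\| \le 2\|F\| \le \|y\|^\beta$. \fin

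The next lemma is a form of Marchaud's inequality. It is the place where sublinear growth is essential.

\begin{lemma} \label{Lem-Trunc}
There is $\lambda=\lambda(\beta)$ such that for every random unit vector $x$ in $X$ one can find $t \ge 1$ with $\big( \E\|U_{tx}F\|^2 \big)^{1/2} \ge t^\beta/4$.
\end{lemma}

\dem The function $\Psi(t)=(\E\|\partial_{tx}F\|^2)^{1/2}$ is continuous, bounded, even and subadditive on $\R$. Let $t$ maximize $\Psi(t)/t^\beta$ over $[1,\infty)$. Then $\Psi(t) \ge t^\beta/2$ and
$$\Psi(st) \le \Psi\big((1+|s|)t\big)+\Psi(t) \le 2(1+|s|)^\beta\Psi(t) \quad \mbox{for} \quad s \in \R.$$
The kernel $\kappa(s)=\lambda\chi(\lambda(s-1))-\lambda\chi(\lambda s)$ has integral $0$, so $\partial_v-U_v=\int\kappa(s)\partial_{sv}\,ds$. Since $|\kappa(s)| \lesssim \lambda^2(1+\lambda|s|)^{-3}$, Minkowski's inequality gives
$$\big( \E\|(\partial_{tx}-U_{tx})F\|^2 \big)^{\frac12} \le 2\Psi(t) \int_\R |\kappa(s)|(1+|s|)^\beta ds \lesssim \lambda^{1-\beta}\Psi(t).$$
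Choose $\lambda$ so that the left-hand side is at most $\Psi(t)/2$. \fin

We now attach a measure on $X^*$ to $F$. The following result is the source of Theorem \ref{thmA} and of our lower bounds on the dimension.

\begin{proposition} \label{Prop-Key}
Let $Y$ and $N$ be as in Theorem \ref{thmA}, let $\beta=(1+\theta)/2$ and $\lambda=\lambda(\beta)$. There exist $c_0=c_0(\theta)>0$, a number $2 \le M \le (2nND)^C$ and a probability measure $\mu$ on $X^*$ with the following property. For every random unit vector $x$ there is $t \ge 1$ such that
$$\int_{X^*} \Prob\big\{ |t\xi(x)|>\lambda \big\} \, \big| \E e^{it\xi(Z)} \big|^2 \, d\mu(\xi) \, \ge \, \frac1M$$
for every random vector $Z$ in $X$ with $(\E\|Z\|^\beta)^{1/\beta} \le c_0D^{-1/\theta}$.
\end{proposition}

\dem We first find $\mu$ and $1 \le M_0 \le (2nND)^C$ such that
\begin{equation} \label{Eq-Spectral}
\|T_\nu F\| \le \frac1{16} + M_0 \|\widehat\nu\|_{L_2(\mu)} \quad \mbox{whenever} \quad \|\nu\| \le C_0.
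\end{equation}
If $\dim Y=N$, take a Euclidean norm with $\|\cdot\|_Y \le |\cdot| \le \sqrt N\|\cdot\|_Y$. By Plancherel's theorem we may take $\mu$ proportional to $|\widehat F(\xi)|^2d\xi$ and $M_0=1+\sqrt N\|F\|$.

If $Y=[Y_0,\Hcal]_\alpha$, then $L_2(X;Y)=[L_2(X;Y_0),L_2(X;\Hcal)]_\alpha$ by \cite[Theorem 5.1.2]{BL76}. Choose an analytic family $F_\zeta$ on the strip with $F_\alpha=F$ and boundary norms at most $2\|F\|$. Calder\'on's inequality \cite[Lemma 4.3.2]{BL76}, applied to $T_\nu F_\zeta$, gives
$$\|T_\nu F\| \le \big(2C_0\|F\|\big)^{1-\alpha} \Big( \int_\R \|T_\nu F_{1+is}\|_{L_2(X;\Hcal)}^2 \, d\omega(s) \Big)^{\frac\alpha2}$$
for a probability measure $\omega$ which depends only on $\alpha$. Let $\mu$ have density proportional to $\int \|\widehat F_{1+is}(\xi)\|_\Hcal^2 \, d\omega(s)$. Then $\|T_\nu F\| \le B\|\widehat\nu\|_{L_2(\mu)}^\alpha$ with $B=2C_0\|F\|$. Since $Bu^\alpha \le \frac1{16}+(16B)^{1/\alpha}u$ for all $u \ge 0$, we obtain \eqref{Eq-Spectral}.

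Now take $t$ from Lemma \ref{Lem-Trunc} and let $V=\E\,T_{tZ}$. By \eqref{Eq-Upper}, for $c_0$ small,
$$\|(\id-V)F\| \le \E\|\partial_{tZ}F\| \le t^\beta(\delta_0+2c_0^\theta) \le \frac{t^\beta}{8C_0}.$$
Hence $(\E\|U_{tx}VF\|^2)^{1/2} \ge t^\beta/8 \ge 1/8$. Apply \eqref{Eq-Spectral} to $U_{tx}V$, take the $L_2$-norm in $x$ and use \eqref{Eq-Symbol}. This proves the assertion with $M=(16C_0M_0)^2$. \fin

\subsection{Proof of Theorem \ref{thmA}}

We may assume $D \le \sqrt n$, since otherwise the lattice $\ell_2^n$ does the job. Thus $M \le (nN)^C$. Let
$$m=32n^3 \qquad \mbox{and} \qquad \varepsilon=\frac{c_1D^{-1/\theta}}{\log n \, \log M},$$
with $c_1=c_1(\theta)$ small. Let $\mathcal{V}$ be the family of open cones
$$\Big\{ \xi \in X^* : \, |\xi(x)| > \frac1m\sum_{j=1}^m|\xi(y_j)| \Big\} \quad \mbox{with} \quad \|x\|=1, \ \ \max_j\|y_j\| \le \varepsilon.$$

\noindent \emph{Step 1. Each cone in $\mathcal{V}$ has $\mu$-measure at least $1/(2M)$.} Let $\gamma_1,\ldots,\gamma_m$ be independent standard Cauchy variables. Set
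$$Z=\frac Bm\sum_{j=1}^m\gamma_jy_j \quad \mbox{with} \quad B=\frac{\log(2M)}{\lambda}.$$
Splitting each $|\gamma_j|$ at height $m$, we get
$$\E\Big(\frac1m\sum_{j=1}^m|\gamma_j|\Big)^\beta \le \big(\E|\gamma_1|1_{\{|\gamma_1|\le m\}}\big)^\beta + m^{1-\beta}\,\E|\gamma_1|^\beta1_{\{|\gamma_1|>m\}} \lesssim_\beta (\log m)^\beta.$$
So Proposition \ref{Prop-Key} applies to $Z$ and the constant vector $x$ when $c_1$ is small. If $\xi$ lies outside the cone and $|t\xi(x)|>\lambda$, then
$$\E e^{it\xi(Z)} = \exp\Big(-\frac{Bt}{m}\sum_{j=1}^m|\xi(y_j)|\Big) \le e^{-B\lambda}=\frac1{2M}.$$
The complement of the cone therefore contributes at most $1/(2M)$ to the integral in Proposition \ref{Prop-Key}, and the claim follows.

\noindent \emph{Step 2. Few functionals meet all the cones.} Whether a given $\xi$ belongs to a cone is decided by the signs of $2^{m+1}$ linear forms in $(x,y_1,\ldots,y_m) \in \R^{(m+1)n}$. Recall that $r$ linear forms on $\R^w$ have at most $(2r+1)^w$ sign patterns. If $\mathcal{V}$ shatters $h$ points, then $2^h \le (2^{m+3}h)^{(m+1)n}$. Thus the VC dimension of $\mathcal{V}$ is $O(m^2n)$. By the net theorem of Haussler and Welzl \cite{HW87}, the members of measure at least $\eta$ in a class of VC dimension $h$ can all be met by $O(\frac h\eta\log\frac{2h}\eta)$ points. We obtain nonzero functionals $\xi_1,\ldots,\xi_L$, with $L \le (nN)^C$, such that each cone in $\mathcal{V}$ contains one of them.

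\noindent \emph{Step 3. The lattice.} Let $E$ be $\R^L$ with the $1$-unconditional norm
$$\|a\|_E=\inf\Big\{ \sum_j\|v_j\| : \, |a_l| \le \sum_j|\xi_l(v_j)| \ \mbox{ for } 1 \le l \le L \Big\},$$
where the infimum runs over finite families in $X$. The map $\iota(x)=(\xi_l(x))_{l}$ is a contraction from $X$ to $E$. It remains to show that $\|\iota(x)\|_E \ge \varepsilon/2$ for unit vectors $x$.

Suppose that nonzero vectors $v_j$ compete in the infimum for $\iota(x)$ and $S=\sum_j\|v_j\| \le \varepsilon/2$. We reduce their number by Maurey's empirical method. Let $W$ take the value $Sv_j/\|v_j\|$ with probability $\|v_j\|/S$, and let $W_1,\ldots,W_{m/2}$ be independent copies of it. By symmetrization, the contraction principle \cite[Theorem 4.12]{LT91} and John's theorem,
$$\E\sup_{\|\xi\|\le1}\Big| \sum_j|\xi(v_j)| - \frac2m\sum_{i=1}^{m/2}|\xi(W_i)| \Big| \le \frac8m\,\E\Big\|\sum_{i=1}^{m/2}\pm W_i\Big\| \le 4S\sqrt{\frac{2n}m}=\frac Sn.$$
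Fix a realization for which the supremum is at most $S/n$. An Auerbach basis $e_1,\ldots,e_n$ of $X$ consists of unit vectors with $\|\xi\| \le \sum_i|\xi(e_i)|$. Let $y_1,\ldots,y_m$ be the vectors $2W_i$ together with $m/(2n)$ copies of each $2Se_i$. They have norm $2S \le \varepsilon$ and
$$\sum_j|\xi(v_j)| \le \frac1m\sum_{j=1}^m|\xi(y_j)| \quad \mbox{for all} \quad \xi \in X^*.$$
The cone determined by $x,y_1,\ldots,y_m$ then contains no $\xi_l$, against Step 2. \fin

\subsection{Proof of Theorem \ref{thmB}}

Since \eqref{Eq-U} involves finitely many vectors, we may assume that $X$ is finite-dimensional. Let $x,y$ satisfy its hypothesis, with $x$ not identically $0$. Reweight the law of $x$ by $\|x\|^Q/\E\|x\|^Q$, and rescale its values to have norm $\|x\|_{L_Q(X)}$. This changes neither side of \eqref{Eq-U}. Do the same for $y$ with exponent $\frac12$. After a common dilation, $\|x\|=1$ and $\|y\|=\varepsilon$ are constant. We must prove $D\varepsilon^\theta \gtrsim 1$, and we may assume $\varepsilon \le 1$.

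Put $\rho=\alpha Q/2$ and fix $\theta<\beta<r<1$ with $\beta<\rho$ and $r \ge \frac12$. Constants below depend only on $\theta,\alpha,Q$. Take $F$ and $t$ from Lemmas \ref{Lem-Window} and \ref{Lem-Trunc}. If $\Delta(\xi)=\E|\xi(y)|^r$, the hypothesis and Markov's inequality give
\begin{equation} \label{Eq-Markov}
\Prob\big\{|\xi(x)|>\lambda\big\} \le \lambda^{-Q}\Delta(\xi)^{\frac Qr}.
\end{equation}
Let $y$ take the values $y_j$ with probabilities $p_j$. Set $Z=\sum_jp_j^{1/r}\gamma_jy_j$ with independent standard symmetric $r$-stable variables $\gamma_j$, so that $\E e^{i\xi(Z)}=e^{-\Delta(\xi)}$. Splitting each $p_j^{1/r}|\gamma_j|$ at height $u$ shows that $\Prob\{\sum_jp_j^{1/r}|\gamma_j|>u\} \lesssim u^{-r}$. Hence $\E\|Z\|^\beta \lesssim \varepsilon^\beta$. By \eqref{Eq-Upper}, the averages $V_s=\E\,T_{stZ}$ satisfy
\begin{equation} \label{Eq-Approx}
\|(\id-V_s)F\| \le t^\beta\big(\delta_0+Cs^\beta D\varepsilon^\theta\big) \quad \mbox{for} \quad s \ge 1.
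\end{equation}

Regard $U_{tx}V_s$ as an operator from $L_2(X;Y)$ to $L_2(\Prob;L_2(X;Y))$. Its norm is at most $C_0$ for any Banach space $Y$. For a Hilbert space, \eqref{Eq-Symbol} and \eqref{Eq-Markov} bound the square of its norm by
$$C_0^2\lambda^{-Q}\sup_{u\ge0}u^{\frac Qr}e^{-2s^ru} \lesssim s^{-Q}.$$
By interpolation, its norm is at most $Cs^{-\rho}$ for our $\alpha$-Hilbertian target. Let $s_j=2^{j/r}s_0$ with $s_0 \ge 1$. Then $V_{s_{j+1}}=V_{s_j}^2$ and
$$\id=(\id-V_{s_0})+\sum_{j=0}^{J-1}V_{s_j}(\id-V_{s_j})+V_{s_J}.$$
Apply this identity to $F$, compose with $U_{tx}$ and let $J\to\infty$. Lemma \ref{Lem-Trunc} and \eqref{Eq-Approx} yield
$$\frac14 \le C_0\big(\delta_0+Cs_0^\beta D\varepsilon^\theta\big)+C\sum_{j\ge0}s_j^{-\rho}\big(\delta_0+Cs_j^\beta D\varepsilon^\theta\big).$$
Recall that $C_0\delta_0=1/32$. If $s_0$ is a large constant, the terms containing $\delta_0$ add up to at most $1/8$. Since $\beta<\rho$, the rest is $O(D\varepsilon^\theta)$. This proves the first assertion. For the second one we need the following known construction.

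\begin{lemma} \label{Lem-Root}
If $E$ is a separable $q$-concave Banach lattice and $1<q<\infty$, then $E^{1/2}$ embeds in a $\frac1q$-Hilbertian space. The distortion depends only on $q$ and the concavity constant.
\end{lemma}

\dem Represent $E$ as a function lattice \cite[Theorem 1.b.14]{LT79}. As in \eqref{Eq-Lat}, composition with $g$ embeds $E^{1/2}$ in a sum of $k_{1/2}$ copies of $E^{(2)}$. This lattice is $2$-convex and $2q$-concave, and we renorm it so that both constants are $1$ \cite[Proposition 1.d.8]{LT79}. By Pisier's theorem \cite{P79}, the complexification of a $p$-convex and $p'$-concave function lattice with constants $1$ is $\frac2{p'}$-Hilbertian for $1<p<2$. Take $p'=2q$. \fin

Let now $f$ be a coarse or uniform embedding of $X$ in a $q$-concave lattice. Increasing $q$ slightly, we may assume $1<q<Q$. Given $\delta>0$, we can rescale the domain and the target so that
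$$\|f(u)-f(v)\| \le \delta+C_\delta\|u-v\|, \qquad \|f(u)-f(v)\| \ge 1 \ \mbox{ if } \ \|u-v\| \ge \tfrac12.$$
Indeed, the first bound comes from subdividing segments. For a coarse embedding we use a scale at which the lower modulus is large. For a uniform embedding we use the modulus of continuity.

On a finite-dimensional subspace, precompose $f$ with a Borel nearest point map onto a very fine net. The range is then countable and lies in a separable sublattice. Compose with the map of Lemma \ref{Lem-Root} and normalize. If $\delta$ is small, the result is $(\frac12,D)$-admissible with $D$ independent of the subspace. The first assertion applies with $\theta=\frac12$ and $\alpha=\frac1q$. \fin

\begin{remark}
The same reduction makes Theorem \ref{thmA} available. If $X$ embeds coarsely or uniformly in some $L_p$ with $p<\infty$, its $n$-dimensional subspaces embed linearly in lattices of dimension $n^{O(1)}$ with distortion $O(\log^2n)$.
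\end{remark}

\section{\bf Applications to $L_p$-distortions} \label{sec2}

To apply Theorem \ref{thmB} we need two random vectors which look alike to every functional and have very different norms. We write $c_Y$ for the least distortion in $Y$. Recall that a lattice has finite cotype exactly when it is $q$-concave for some $q<\infty$.

\subsection{Schatten classes}

We use real matrices. The complex case follows, since complex $k\times k$ matrices sit inside real $2k\times2k$ matrices.

\begin{corollary} \label{Cor-Schatten}
Let $Y$ be infinite-dimensional, and either a lattice of finite cotype or a space $L_p(\mathcal{M})$ with $1<p<\infty$. Then, for $1\le q\le\infty$,
$$c_Y\big((S_q^k)^\theta\big) \, \asymp_{\theta,Y} \, k^{\theta|\frac12-\frac1q|}.$$
\end{corollary}

\dem Consider the matrices $\Sigma=(\varepsilon_{ij})$ and $\Gamma=(\varepsilon_i\varepsilon_j')$, built from independent random signs. By the Khintchine inequalities of orders one and two,
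\begin{equation} \label{Eq-Khintchine}
\|\xi(\Sigma)\|_{L_r} \asymp_r \|\xi\|_2 \asymp_r \|\xi(\Gamma)\|_{L_r} \quad \mbox{for} \quad 0<r<\infty.
\end{equation}
We have $\|\Gamma\|_q=k$. Since $\|\Sigma\|_2=k$ and $\E\|\Sigma\|_\infty\lesssim\sqrt k$, all moments of $\|\Sigma\|_q$ have order $k^{1/2+1/q}$. Testing \eqref{Eq-U} on $(\Gamma,C\Sigma)$ and on $(\Sigma,C\Gamma)$ gives $K\gtrsim_Qk^{|1/2-1/q|}$. An embedding with distortion $D$ in $L_p(\mathcal{M})$ gives $K\lesssim D^{1/\theta}$ by Theorem \ref{thmB}. For a lattice, Lemma \ref{Lem-Root} produces a $(\theta/2,C\sqrt D)$-admissible map and the same bound.

Conversely, $S_q^k$ is $k^{|1/2-1/q|}$-isomorphic to a Euclidean space. Snowflakes of finite-dimensional Euclidean spaces embed with bounded distortion in finite-dimensional Euclidean spaces \cite[Theorem 1]{NR26}, and these embed in $Y$ by Dvoretzky's theorem. \fin

\subsection{Quotients of $\ell_q$}

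For $q \le 2$ the space $\ell_q$ embeds coarsely in a Hilbert space. Its quotients may behave very differently.

\begin{corollary}
For $1<q<2$, some quotient of $\ell_q$ embeds neither coarsely nor uniformly in any Banach lattice of finite cotype.
\end{corollary}

\dem By Kashin's theorem \cite{K77}, there is an $n$-dimensional subspace $V\subset\R^{2n}$ on which the normalized $L_1$ and $L_2$ norms are equivalent with an absolute constant. By H\"older's inequality the same holds for $L_{1/2}$. Let $X_n=\ell_q^{2n}/V^\perp$, whose dual is $V\subset\ell_{q'}^{2n}$. Let $x$ be the class of a random sign vector $\varepsilon$, and let $y$ be the class of $C_Q\sqrt n\,e_j$ with $j$ uniformly distributed. For $Q \ge 2$ and $C_Q$ large, the hypothesis of \eqref{Eq-U} holds. If $P$ is the orthogonal projection onto $V$, then
$$n=\E\langle P\varepsilon,\varepsilon\rangle \le \big(\E\|P\varepsilon\|_{q'}^2\big)^{\frac12}\big(\E\|x\|^2\big)^{\frac12} \lesssim_q n^{\frac1{q'}}\|x\|_{L_Q(X_n)}.$$
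Hence $K\gtrsim_{q,Q}n^{1/q-1/2}$. The $\ell_q$-sum of the spaces $X_n$ is a quotient of $\ell_q$ which fails \eqref{Eq-U} for all $Q\ge2$, and Theorem \ref{thmB} applies. \fin

\section{\bf Applications to Assouad's theorem} \label{sec3}

We now prove Theorems \ref{thmC} and \ref{thmD}. The lower bounds come first, since they follow directly from Section \ref{sec1}.

\subsection{Lower bounds}

Let $X^\theta$ embed with distortion $D$ in dimension $N$. Comparing Hausdorff dimensions gives $N\ge n=\dim X \ge 2$. Our lower bounds are trivial when $D>\sqrt n$, so we exclude that case. Proposition \ref{Prop-Key} then gives
\begin{equation} \label{Eq-Test}
\sup_{\xi\in X^*} \ \Prob\big\{|\xi(x)|>\lambda\big\} \, \big|\E e^{i\xi(Z)}\big|^2 \, \ge \, N^{-C}
\end{equation}
for every random unit vector $x$ and every $Z$ with $\E\|Z\|\le c_0D^{-1/\theta}$. In this subsection constants may depend on $\theta$, and $\varepsilon \le 1$ is a small constant multiple of $D^{-1/\theta}$.

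\noindent A) General norms. Let $n\ge d^3$. Halfspaces in $\R^n$ have VC dimension $n+1$. By the uniform law of large numbers \cite[Section 8.3]{V18}, there are $m\lesssim ne^{2d}$ points $u_1,\ldots,u_m\in\{\pm n^{-1/2}\}^n$ whose empirical measure is within $e^{-d}$ of the uniform measure on every halfspace. Define
$$\|z\|=\max\Big\{|z|, \ d\max_{1\le i\le m}|\langle u_i,z\rangle|\Big\}.$$
Then $|z|\le\|z\|\le d|z|$. Let $x=u_i/d$ with $i$ uniformly distributed, which is a unit vector. Let $Z=\varepsilon G/\sqrt n$ with $G$ a standard Gaussian vector. We have $\E\|Z\|\lesssim\varepsilon(1+d\sqrt{\log (2m)/n})\lesssim\varepsilon$. By Hoeffding's inequality, the expression in \eqref{Eq-Test} is at most
$$\Big(2\exp\Big(-\frac{\lambda^2d^2n}{2|\xi|^2}\Big)+2e^{-d}\Big)\exp\Big(-\frac{\varepsilon^2|\xi|^2}n\Big) \le 4e^{-\lambda\varepsilon d}.$$
Thus $\log N\gtrsim\varepsilon d$, which is the lower bound in Theorem \ref{thmC}.

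\noindent B) Schatten classes. Let $d=k^{1/s-1/2}$ and $h=\lfloor(\varepsilon d)^{2s/(2+s)}\rfloor$, so that
$$h\le k^{\frac13} \qquad \mbox{and} \qquad \varepsilon^2d^2h^{-\frac2s}\ge h.$$
We show that $\log N\gtrsim h$, and may assume that $h$ and $k$ are large. Let $G$ be a standard Gaussian $k\times k$ matrix. Let $G_h$ be the product of independent standard Gaussian matrices of sizes $k\times h$ and $h\times k$. The usual estimates for extreme singular values \cite[Chapters 4 and 7]{V18} give
$$\E\|G\|_q\lesssim k^{\frac12+\frac1q} \qquad \mbox{and} \qquad \E\|G_h\|_q\lesssim kh^{\frac1q}.$$
They also give $\|G\|_q\gtrsim k^{1/2+1/q}$ and $\|G_h\|_q\ge kh^{1/q}/4$ outside an event of probability $Ce^{-ck}$. If $\xi$ has singular values $\sigma_j$, then $\E e^{\zeta\xi(G_h)}=\prod_j(1-\zeta^2\sigma_j^2)^{-h/2}$ for $\zeta$ imaginary, or real with $|\zeta|<1/\|\xi\|_\infty$. Taking $\zeta=i$ and $\zeta=\pm1/(2\|\xi\|_2)$, we obtain
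\begin{equation} \label{Eq-Wishart}
\big|\E e^{i\xi(G_h)}\big|^2\le\big(1+\|\xi\|_2^2\big)^{-h} \quad \mbox{and} \quad \Prob\big\{|\xi(G_h)|>4h\|\xi\|_2\big\}\le2e^{-h}.
\end{equation}

If $q\le2$, take $x=G/\|G\|_q$ and $Z=\varepsilon G_h/(kh^{1/q})$. When $\|\xi\|_2\ge kh^{1/q}/\varepsilon$, the second factor in \eqref{Eq-Test} is at most $2^{-h}$ by \eqref{Eq-Wishart}. Otherwise, the first factor is at most $Ce^{-ck}+2\exp(-c\varepsilon^2d^2h^{-2/s})$.

If $q>2$, take $x=G_h/\|G_h\|_q$ and $Z=\varepsilon G/k^{1/2+1/q}$. When $\|\xi\|_2\le\lambda kh^{-1/s}/16$, the first factor is at most $Ce^{-ck}+2e^{-h}$ by \eqref{Eq-Wishart}. Otherwise, the second factor is at most $\exp(-c\varepsilon^2d^2h^{-2/s})$.

In all cases $N^{-C}\le Ce^{-ch}$. Since $d^{2s/(2+s)}=k^{(2-s)/(2+s)}$, this proves the lower bound in Theorem \ref{thmD}.

\subsection{Sampling frequencies}

In the rest of the paper $X=(\R^n,\|\cdot\|)$, with $n \ge 2$ and coordinates chosen so that $|z|\le\|z\|$. We say that a family $\mathcal{F}$ of real functions on $X$ has \emph{cost} at most $M$ if there is a single random vector $\xi$ in $\R^n$ such that every $\varphi\in\mathcal{F}$ can be written as
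$$\varphi(z)=\im\E\big[h_\varphi e^{i\langle\xi,z\rangle}\big] \quad \mbox{with} \quad \|h_\varphi\|_{L_4}\le M \quad \mbox{and} \quad \big\|1+|\xi|\big\|_{L_6}\le M.$$
The union of two such families has cost at most $2M$, by mixing the two probability spaces. The next result combines random Fourier features \cite{RR07} with shifted grids and Assouad's sum over scales \cite{A83}.

\begin{proposition} \label{Prop-Sample}
Let $\mathcal{F}$ have cost at most $M$ and let $B\ge1$. Assume that each $\varphi\in\mathcal{F}$ vanishes at $0$, is bounded by $B$ and is $B$-Lipschitz on $X$. Assume also that for each $z$ with $\frac14\le\|z\|\le\frac12$, some $\varphi\in\mathcal{F}$ satisfies $|\varphi(z)|\ge1/B$. Then $X^\theta$ embeds with distortion $C(\theta,B)$ in a normed space of dimension at most $C(\theta,B)(nM)^C$, with $C$ absolute.
\end{proposition}

\dem Implicit constants may depend on $B$. Put $\eta=1/(4B)$. Using a net in the annulus, pass to a finite subfamily with $\log|\mathcal{F}|\lesssim n$ for which the last assumption holds with $2\eta$ in place of $1/B$.

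Let $M_1=2M^5/\eta$, and let $\tilde h_\varphi$ be the restriction of $h_\varphi$ to the event $(1+|\xi|)^2|h_\varphi|\le M_1$. Replacing $h_\varphi$ by $\tilde h_\varphi$ changes $\varphi$ and its Euclidean gradient by at most
$$M_1^{-1}\,\E\big[(1+|\xi|)^3|h_\varphi|^2\big]\le M^5/M_1=\eta/2.$$
The random function $\tilde h_\varphi e^{i\langle\xi,z\rangle}$, its gradient and its Hessian are bounded by $M_1$. Take $L$ independent samples $\omega_l$ and write $\xi_l=\xi(\omega_l)$. Set
$$\tilde\varphi(z)=\im\frac1L\sum_{l=1}^L\tilde h_\varphi(\omega_l)e^{i\langle\xi_l,z\rangle} \qquad \mbox{and} \qquad \Omega=[-2(n+1),2(n+1)]^n.$$
Apply Hoeffding's inequality to $\tilde\varphi$ and its partial derivatives, with accuracy $\eta/(4\sqrt n)$, for all $\varphi \in \mathcal{F}$ and all points of a Euclidean $\eta/(8M_1)$-net of $2\Omega$. A union bound shows that for some $L\lesssim n^2M_1^2\log(nM_1)$ and some choice of samples,
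$$|\tilde\varphi-\varphi|\le\eta \quad \mbox{and} \quad |\nabla\tilde\varphi-\nabla\varphi|\le\eta \quad \mbox{on } 2\Omega, \mbox{ for all } \varphi\in\mathcal{F}.$$

Let $Y_1$ be the quotient of $\C^L$ by the kernel of the real seminorm
$$\|w\|=\sup_{\varphi\in\mathcal{F}}\,\sup_{v\in\Omega}\Big|\im\frac1L\sum_{l=1}^L\tilde h_\varphi(\omega_l)e^{-i\langle\xi_l,v\rangle}w_l\Big|.$$
Define $\Phi(u)=(e^{i\langle\xi_l,u\rangle})_l$ for $u\in\Omega$. At $w=\Phi(u)$ the expression inside the modulus equals $\tilde\varphi(u-v)$. Hence $\Phi$ is bounded by $B+1$ and is $(B+1)$-Lipschitz. Moreover, if $u,v\in\Omega$ and $\frac14\le\|u-v\|\le\frac12$, then
$$\|\Phi(u)-\Phi(v)\|\ge\max_{\varphi\in\mathcal{F}}|\tilde\varphi(u-v)-\tilde\varphi(0)|\ge\eta.$$

Multiply $\Phi$ by $\min\{1,\mathrm{dist}_X(u,X\setminus\Omega)\}$ and extend the product periodically to $X$. Let $\Psi:X\to\ell_\infty^{n+1}(Y_1)$ list its translates by $4j(1,\ldots,1)$ for $0\le j\le n$. Each coordinate of a point $u$ is at distance less than $2$ from the walls of at most one of these $n+1$ tilings. So in some tiling $u$ is at distance at least $2$ from the boundary of its cube, both in $|\cdot|$ and in $\|\cdot\|$. Consequently,
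$$\eta\,1_{\{\frac14\le\|u-v\|\le\frac12\}}\le\|\Psi(u)-\Psi(v)\|\lesssim\min\{1,\|u-v\|\} \quad \mbox{for all} \quad u,v\in X.$$

Finally, fix an integer $\ell$ and define $f=(f_1,\ldots,f_\ell)$, with the maximum norm, by
$$f_i(u)=\sum_{j\in i+\ell\mathbb{Z}}2^{j\theta}\big(\Psi(2^{-j}u)-\Psi(0)\big).$$
Summing two geometric series gives $\|f(u)-f(v)\|\lesssim_\theta\|u-v\|^\theta$. For the lower bound, choose $j$ with $\frac14<2^{-j}\|u-v\|\le\frac12$. The $j$-th term contributes at least $\eta2^{j\theta}$. The other terms in its residue class contribute $\lesssim_\theta2^{j\theta}(2^{-\ell\theta}+2^{-\ell(1-\theta)})$. It suffices to take $\ell=\ell(\theta,B)$ large. \fin

Our families are built by multiplying Fourier transforms by polynomials. Let $|P|_1$ denote the sum of the moduli of the coefficients of $P$.

\begin{lemma} \label{Lem-Poly}
If $\mathcal{F}$ has cost at most $M$ and $P$ is a real polynomial of degree at most $2J$, $J \ge 1$, then $\{\varphi(z) P(z)e^{-|z|^2}:\varphi\in\mathcal{F}\}$ has cost at most $(CJ)^Jn(1+|P|_1)M$.
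\end{lemma}

\dem Let $\gamma$ be an independent Gaussian vector with covariance $2I$, so that $\E e^{i\langle\gamma,z\rangle}=e^{-|z|^2}$. For a multi-index $\kappa$, integration by parts gives $z^\kappa e^{-|z|^2}=\E[H_\kappa(\gamma)e^{i\langle\gamma,z\rangle}]$. Here $H_\kappa$ is a multiple of a product of Hermite polynomials, with $\|H_\kappa\|_{L_2}^2=2^{-|\kappa|}\kappa!$. By hypercontractivity, $\|H_\kappa\|_{L_4}\le3^{|\kappa|/2}\|H_\kappa\|_{L_2}\le(CJ)^J$. Expand $P$ in monomials and use the frequency $\xi+\gamma$. \fin

\subsection{General normed spaces}

A Gaussian frequency with large variance can be shifted by a functional $a$ at little cost. However, its Fourier transform decays too fast to be Lipschitz with a good constant. A truncated exponential series corrects this.

\begin{lemma} \label{Lem-Gauss}
Let $J\ge1$ be an integer and $d>0$. To each $a\in\R^n$ with $\|a\|_{X^*}\le1$ and $|a|\le d$ one can assign a function $\varphi_a$ which vanishes at $0$, is bounded by $1$, is $8$-Lipschitz on $X$ and satisfies
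$$|\varphi_a(z)|\ge\tfrac12|\langle a,z\rangle| \quad \mbox{for} \quad \|z\|\le\tfrac12.$$
This family has cost at most $M$, with $\log M\lesssim J\log(nJ)+d^2/J$.
\end{lemma}

\dem Let $\Pi$ be a Poisson variable with mean $Ju$. Consider the Sz\'asz--Mirakyan approximation of $(1-u)_+$, namely
$$b(u)=\E\Big(1-\frac\Pi J\Big)_+=e^{-Ju}\sum_{j<J}\Big(1-\frac jJ\Big)\frac{(Ju)^j}{j!}.$$
We have $(1-u)_+\le b(u)\le1$ and $b'(u)=-\Prob\{\Pi<J\}$. Chebyshev's inequality gives $|b'(u)|\le4/u$ for $u\ge2$. Thus $\sqrt u\,|b'(u)|\le3$ for all $u \ge 0$, and $b(|z|^2)$ is $6$-Lipschitz. The functions
$$\varphi_a(z)=\sin\langle a,z\rangle \, b(|z|^2) \, e^{-|z|^2}$$
therefore have the stated pointwise properties.

Let $\xi$ be a centered Gaussian vector with covariance $2JI$, and let $h_a$ be the density of the law of $\xi+a$ with respect to that of $\xi$. Then
$$\im\E\big[h_a(\xi)e^{i\langle\xi,z\rangle}\big]=\sin\langle a,z\rangle\,e^{-J|z|^2} \qquad \mbox{and} \qquad \|h_a\|_{L_4}=\exp\Big(\frac{3|a|^2}{4J}\Big).$$
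Now apply Lemma \ref{Lem-Poly} to $P(z)=e^{J|z|^2}b(|z|^2)$, which satisfies $|P|_1\le(en)^J$. \fin

\noindent {\bf Proof of Theorem \ref{thmC}.} Only the upper bound remains. Choose coordinates with $|z|\le\|z\|\le d|z|$, where $d=d_X$. Every $a$ in the dual unit ball has $|a|\le d$. So the family of Lemma \ref{Lem-Gauss} satisfies the assumptions of Proposition \ref{Prop-Sample} with $B=8$. Taking $J=\lceil d/\sqrt{\log n}\rceil$, we get an embedding with distortion at most a constant $D_\theta$ and
$$\log N\lesssim_\theta d\sqrt{\log n}+\log n.$$
For $D \ge D_\theta$, let $K=\min\{d,(D/D_\theta)^{1/\theta}\}$. Apply the above to the norm $\max\{|z|,\|z\|/K\}$, which is $K$-equivalent to $\|\cdot\|$ and $(d/K)$-equivalent to $|\cdot|$. \fin

\subsection{Schatten classes}

Here Gaussian frequencies handle only part of each functional. For the rest we use frequencies of rank two, whose Fourier transforms are determinants.

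\noindent {\bf Proof of Theorem \ref{thmD}.} Only the upper bound remains. By Hermitian dilation, which doubles $k$, it suffices to treat the space $X$ of Hermitian $k\times k$ matrices with the norm $\|\cdot\|_q$. Let
$$d=k^{\frac1s-\frac12} \quad \mbox{and} \quad J=100\big\lceil k^{\frac{2-s}{2+s}}\big\rceil, \quad \mbox{so that} \quad d^2\le J^{1+\frac2s}.$$
We fix a Euclidean norm $|\cdot|\le\|\cdot\|_q$ and a parameter $\sigma$ as follows:
$$|z|=\|z\|_2, \ \ \sigma=J^{\frac1s} \quad \mbox{if } q\le2; \qquad |z|=\frac{\|z\|_2}d, \ \ \sigma=J^{-\frac1s} \quad \mbox{if } q>2.$$
Let $\mathcal{F}_1$ be the family of Lemma \ref{Lem-Gauss}, for this $J$ and the functionals of Euclidean length at most $J$. Its cost is at most $k^{CJ}$. We construct a second family $\mathcal{F}_2$ of the same cost so that Proposition \ref{Prop-Sample} applies to $\mathcal{F}_1\cup\mathcal{F}_2$ with an absolute constant $B$. This gives $\log N\lesssim_\theta J\log k$, after enlarging $D_\theta$ if necessary.

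\noindent \emph{Step 1. The envelope.} Given $z$ with eigenvalues $z_j$, let $W=(I-i\sigma z)^{-1}-I$. This is a normal matrix with eigenvalues
$$w_j=-p_j+\frac{i\sigma z_j}{1+\sigma^2z_j^2}, \quad \mbox{where} \quad p_j=\frac{\sigma^2z_j^2}{1+\sigma^2z_j^2}=|w_j|^2.$$
By the resolvent identity, $z\mapsto W$ is $\sigma$-Lipschitz in $S_q$. Let $\Pi$ be a sum of independent Bernoulli variables with means $p_j$, and let $\tau=\E\Pi/J$. Define
$$b(z)=\E\Big(1-\frac\Pi J\Big)_+=\frac{P(z)}{\det(I+\sigma^2z^2)}, \qquad P(z)=\sum_{j<J}\Big(1-\frac jJ\Big)\sigma^{2j}e_j(z).$$
Here $e_j(z)$ is the $j$-th elementary symmetric function of $z_1^2,\ldots,z_k^2$. It equals the sum of the squared moduli of the $j\times j$ minors of $z$. Hence $P$ has degree at most $2J$, and $|P|_1\le k^{CJ}$ in the orthonormal coordinates given by the rescaled real and imaginary parts of the entries.

If $q\le2$, then $p_j\le|\sigma z_j|^q$ and $\tau\le\|z\|_q^q$. If $q>2$, then $\tau\le\sigma^2d^2\|z\|_q^2/J\le\|z\|_q^2$. In both cases
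\begin{equation} \label{Eq-Envelope}
b(z)\ge1-\tau\ge\tfrac12 \quad \mbox{for} \quad \|z\|_q\le\tfrac12.
\end{equation}
We claim that $b$ is Lipschitz on $X$ with an absolute constant. First,
$$\Big|\frac{\partial b}{\partial p_j}\Big|\le\frac{\Prob\{\Pi\le J\}}J\le\frac{e^2\,\E e^{-2\Pi/J}}J\le\frac{e^{2-\tau}}J \qquad \mbox{and} \qquad \Big|\frac{dp_j}{dz_j}\Big|\le2\sigma\sqrt{p_j}.$$
Since $b$ is smooth and unitarily invariant, its gradient for the trace pairing has eigenvalues $\partial b/\partial z_j$. Therefore
$$\|\nabla b(z)\|_{q'}\lesssim e^{-\tau}\,\frac\sigma J\,\big\|(\sqrt{p_j})_j\big\|_{q'}.$$
If $q\le2$, the last norm is at most $(J\tau)^{1/q'}$ because $p_j\le1$, and the bound becomes $e^{-\tau}\tau^{1/q'}$. If $q>2$, the last norm is at most $d\sqrt{J\tau}$, and the bound is at most $e^{-\tau}\sqrt\tau$. This proves the claim.

\noindent \emph{Step 2. The oscillating factor.} Let $g,g'$ be independent standard complex Gaussian vectors in $\C^k$. Our frequency is the functional
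$$\xi(z)=\sigma\langle zg,g\rangle-\sigma\langle zg',g'\rangle.$$
The sixth moment of $|\xi|$ is polynomial in $k$. Let $a$ be positive semidefinite with $\|a\|_{q'}\le1$, and put $A=a/\sigma$. We change the law of $g$ by a density $h$ and write
$$\E\big[h\,e^{i\xi(z)}\big]=\frac{R(z)}{\det(I+\sigma^2z^2)}.$$
The function $R$ is computed by Gaussian integration in each of two cases:
\begin{itemize}
\item If $q\le2$, we give $g$ the covariance $I+A$. Then
$$R(z)=\det\big(I-A^{\frac12}WA^{\frac12}\big)^{-1}.$$
The eigenvalues $A_j$ of $A$ satisfy $A_j\le1/\sigma\le\frac1{10}$ and $\sum_jA_j^2\le d^2/\sigma^2\le J$. Hence $\E h^4=\prod_j(1+A_j)^{-3}(1-3A_j)^{-1}\le e^{CJ}$.

\vskip3pt

\item If $q>2$, we only use $a$ of rank at most $J$. Fix an orthonormal eigenbasis of $a$ and a vector $\varepsilon$ of independent random signs in that basis. We shift $g$ by $v=A^{1/2}\varepsilon$. Then
$$R(z)=\E_\varepsilon\exp\big\langle A^{\frac12}WA^{\frac12}\varepsilon,\varepsilon\big\rangle.$$
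Since $\langle v,v\rangle=\tr A\le J^{1-1/s}/\sigma=J$, we have $\|h\|_{L_4}\le e^{3J}$.
\end{itemize}
In both cases $R$ is a function of $T=A^{1/2}WA^{1/2}$, which lies in the convex set $\{T+T^*\le0\}$. On this set, both functions are bounded by $1$ and are $1$-Lipschitz for the trace norm. For the first one, this holds because $\|(I-T)^{-1}\|_\infty\le1$. For the second one, it holds because the exponential has modulus at most $1$ and $\E|\langle S\varepsilon,\varepsilon\rangle|\le\|S\|_1$ for every matrix $S$. By H\"older's inequality, $z\mapsto T$ is Lipschitz from $S_q$ to $S_1$ with constant $\sigma\|A\|_{q'}\le1$. Thus $|R|\le1$ and $R$ is $1$-Lipschitz on $X$.

Let $\mathcal{F}_2$ consist of the functions
$$\varphi(z)=\im R(z)\,b(z)\,e^{-|z|^2}=\im\E\big[h\,e^{i\xi(z)}\big]\,P(z)\,e^{-|z|^2},$$
for all the above choices of $a$ and eigenbasis. They vanish at $0$, are bounded by $1$ and are uniformly Lipschitz. Their cost is at most $k^{CJ}$ by Lemma \ref{Lem-Poly}.

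\noindent \emph{Step 3. Separation.} Let $\frac14\le\|z\|_q\le\frac12$. Diagonalize $z$ with $|z_1|\ge|z_2|\ge\cdots$. Choose $a_1\ge a_2\ge\cdots\ge0$ with $\|(a_j)\|_{q'}=1$ and $\sum_ja_j|z_j|=\|z\|_q$. Define
$$\mathsf{S}=\{j : j\le J\} \quad \mbox{if } q\le2, \qquad \mathsf{S}=\{j : j>J\} \quad \mbox{if } q>2.$$
The diagonal functional with entries $a_j\operatorname{sgn}(z_j)1_{\mathsf{S}}(j)$ has Euclidean length at most $J$. Indeed, if $q\le2$ its length is at most $\sqrt J$. If $q>2$, then $a_j\le J^{-1/s}$ on $\mathsf{S}$, and its squared length is at most $d^2J^{1-2/s}\le J^2$. So if $\sum_{j\in\mathsf{S}}a_j|z_j|\ge\frac18$, some $\varphi\in\mathcal{F}_1$ satisfies $|\varphi(z)|\ge\frac1{16}$.

Otherwise, there is a set $\mathsf{A}$ disjoint from $\mathsf{S}$ on which $z_j$ has constant sign and
$$\frac1{16}\le\sum_{j\in\mathsf{A}}a_j|z_j|\le\frac12.$$
We have $\sigma|z_j|\le1$ on $\mathsf{A}$. For $q\le2$ this follows from $|z_j|\le J^{-1/q}$, and for $q>2$ from $\sigma\le1$. Use the diagonal matrix $a=(a_j1_{\mathsf{A}}(j))$ and the eigenbasis of $z$ in Step 2. When $q>2$ its rank is at most $J$, as required. The numbers $T_j=a_jw_j/\sigma$ for $j\in\mathsf{A}$ have nonpositive real parts and imaginary parts of one sign. They satisfy
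$$\sum_{j\in\mathsf{A}}|T_j|\le\frac12 \qquad \mbox{and} \qquad \sum_{j\in\mathsf{A}}|\im T_j|\ge\frac1{32}.$$
Now $R(z)$ equals $\prod_j(1-T_j)^{-1}$ or $\prod_je^{T_j}$. In either case, the $j$-th factor has modulus at least $e^{-|T_j|}$. Its argument has the sign of $\im T_j$, and size between $|\im T_j|/2$ and $|T_j|$. Hence $|R(z)|\ge e^{-1/2}$ and $\frac1{64}\le|\arg R(z)|\le\frac12$. Together with \eqref{Eq-Envelope}, this gives $|\varphi(z)|\gtrsim1$ and completes the proof. \fin

\begin{remark} \label{Rem-Log}
These embeddings do not come from \eqref{Eq-Lat}. If $x$ is a random vector in a lattice $E$ of dimension $L \ge 2$ and $Q\ge1$, then
$$\E\|x\|_E\le\E\max_l\frac{|x_l|}{\|x_l\|_{L_Q}}\ \big\|(\|x_l\|_{L_Q})_l\big\|_E\le L^{\frac1Q}\big\|(\|x_l\|_{L_Q})_l\big\|_E.$$
Let $\iota:S_1^k\to E$ be linear, and take $x=\iota(\Sigma)$ and $Q=2+\log L$. The upper Khintchine constant for $\Sigma$ in \eqref{Eq-Khintchine} is $O(\sqrt Q)$, so $\E\|\iota(\Sigma)\|\lesssim\sqrt{\log L}\ \E\|\iota(\Gamma)\|$. Thus $\iota$ has distortion $\gtrsim\sqrt{k/\log L}$, and bounded distortion requires $L\ge e^{ck}$. In contrast, Theorem \ref{thmD} embeds the snowflake with bounded distortion and $\log N\asymp k^{1/3}\log k$. For $L=N^{O(1)}$ the linear distortion is then $\gtrsim\log N/(\log\log N)^{3/2}$, while Theorem \ref{thmA} gives $O(\log N\log\log N)$.
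\end{remark}

\end{document}
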